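\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,parskip}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\OPT}{\textup{\textsc{Opt}}}
\newcommand{\LP}{\textup{\textsc{LP}}}
\newcommand{\Est}{\textup{\textsc{Est}}}
\newcommand{\LoC}{\textup{\textsc{LearnOrCut}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ent}{\operatorname{ent}}

\title{Learning to Cut: A Near-Optimal Algorithm for Online Multicut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online multicut problem, a graph with $n$ vertices and edge costs is known in advance, and $k$ pairs of vertices arrive in adversarial order. Each pair must be disconnected on arrival by deleting edges irrevocably. The problem was introduced in 2004, and since 2008 its competitive ratio has been known to lie between $\Omega(\log n)$ and $O(\log^2 n)$. Is the second logarithm necessary, as it is for online set cover?

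\medskip
We show that it is not, by giving a randomized $O(\log n\log\log k)$-competitive algorithm. This is optimal up to the $\log\log k$ factor. We adapt the reduction of Gupta, Molinaro and Russo from random-order covering to online convex optimization, and show that for cut problems it can be made to work without random order. The same ratio holds for vertex multicut, symmetric directed multicut and directed subset feedback vertex set. We also obtain deterministic ratios of $O(\log n\log k)$ for all four problems, and the tight ratio $\Theta(\log n)$ for multicut on trees.
\end{abstract}

\section{Introduction}

In the online \emph{multicut} problem, we are given an undirected graph $G=(V,E)$ with $n$ vertices and edge costs. An adversary presents pairs $(s_1,t_1),\dots,(s_k,t_k)$ one at a time. Before seeing the next pair, the algorithm must delete enough edges to disconnect the current one, and a deleted edge never comes back. An algorithm is $\rho$-competitive if, on every fixed sequence of pairs, its expected cost is at most $\rho$ times the cost $\OPT$ of the cheapest edge set that separates them all. Offline, region growing gives an $O(\log k)$-approximation~\cite{GVY96}. How much more must we pay for not knowing the pairs?

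Alon, Awerbuch, Azar, Buchbinder and Naor~\cite{AAABN06} introduced the problem. They showed how to maintain an $O(\log n)$-competitive \emph{fractional} solution, and gave deterministic algorithms with ratio $O(\log^3 n\log\log n)$ in general graphs and $O(\log^2 n)$ on trees. Their algorithm for general graphs first replaces the graph by a tree. R\"acke's optimal tree decompositions improve this step and lead to a randomized ratio of $O(\log^2 n)$~\cite{Rac08}. To our knowledge this is still the best upper bound. The best lower bound is $\Omega(\log n)$, and it holds on a path.

There is a natural reason to expect two logarithms. Solving the linear programming relaxation online loses a factor $\Omega(\log n)$, and so does rounding it, even offline. For online set cover the two corresponding losses really do multiply, up to lower-order factors~\cite{AAABN09,Lev26}.

For set cover, the product becomes a sum when the elements arrive in random order~\cite{GKL21}. Gupta, Molinaro and Russo~\cite{GMR25} explained this through online convex optimization (OCO). Their algorithm samples from the current iterate of a low-regret learner. One logarithm is the total drop of a potential, the other is the regret, and regret is an additive term. Random order is what connects the learner's feedback to the potential. We show that for multicut the algorithm's own coins can make this connection, whatever the order.

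\subsection{Our Results}

\begin{theorem*}
The following online problems have randomized $O(\log n\log\log k)$-competitive algorithms that run in expected polynomial time:
\begin{enumerate}[nosep,label=(\roman*)]
\item multicut in undirected graphs with edge costs,
\item multicut in undirected graphs with vertex costs,
\item symmetric multicut in directed graphs, and
\item subset feedback vertex set in directed graphs.
\end{enumerate}
Each also has a deterministic polynomial-time $O(\log n\log k)$-competitive algorithm.
\end{theorem*}

Problems (ii)--(iv) are defined in Section~\ref{sec:apps}. Inside $O(\cdot)$, we read $\log k$ and $\log\log k$ as being at least $1$. The algorithms know neither $k$ nor $\OPT$, the guarantees hold against the fractional optimum, and $k$ may be replaced by $\min(k,n)$.

The randomized competitive ratio of online multicut is therefore $(\log n)^{1+o(1)}$. We do not remove the last factor of $\log\log k$ in general graphs. On trees we do: Appendix~\ref{sec:trees} shows that the ratio there is $\Theta(\log n)$, for both deterministic and randomized algorithms. For (ii)--(iv) we know of no earlier online bounds. As a function of $n$, our ratio for (iii) and (iv) equals that of the classical \emph{offline} rounding algorithms~\cite{Sey95,ENSS98,ENRS00}.

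\subsection{Our Techniques}

Imagine first that we are handed an optimal fractional solution $x^\star$, that is, edge lengths that put every requested pair at distance at least $1$. When a connected pair $(s,t)$ arrives, we grow a ball around $s$ and delete its boundary $B$. Let $\Delta_e$ be the resulting drop in the logarithm of the size of the component containing $e$. An argument of Seymour~\cite{Sey95} finds a ball for which, up to a small additive term,
\[
 c(B)\le O(\log\log k)\cdot\sum_e c_e\,\Delta_e\,x^\star_e .
\]
The drops of any one edge add up to at most $\ln n$ over the whole run. So the total cost is $O(\log n\log\log k)\cdot\OPT$, in any arrival order. Two obstacles separate this from an online algorithm.

\begin{enumerate}
\item We do not have $x^\star$. Using the increasing fractional solution of~\cite{AAABN06} in its place would cost another logarithm. Following~\cite{GMR25}, we instead let an OCO algorithm propose the lengths $x$. If some $s$--$t$ path is short, we reward the learner for lengthening it. Otherwise we find a ball, and give the learner the bill $\sum_e c_e\Delta_ex_e$ as a linear \emph{loss}. Lengths thus fall as well as rise. Low regret says that our total bill is at most a constant times the bill that $x^\star$ would have received for the same cuts, plus an additive term. The bill of $x^\star$ still telescopes, even though the cuts were chosen using other lengths.

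\item The additive term grows with the size of the gradients, and a single $\Delta_e$ can be as large as $\ln n$. This would bring back $\log^2 n$. We therefore treat each cut as an \emph{offer}. We accept it with probability $q\approx1/\ln n$, and always pass a $q$ fraction of its bill to the learner. After a rejection we try again with the new lengths. Now the gradients are bounded, and the loss on each edge tracks the expected drop in its potential.
\end{enumerate}

The template of sampling against a black-box learner and paying with a logarithmic potential comes from~\cite{GMR25}. The reward for short paths is the multiplicative update of~\cite{AAABN06}, and Lemma~\ref{lem:cut} is Seymour's argument written in terms of entropy. The new step is to give each edge its own potential and to feed its expected drop back to the learner.

\medskip\textbf{Paper Organization:} Section~\ref{sec:oco} states the regret bound. Section~\ref{sec:warm} gives the complete proof for undirected edge multicut. Section~\ref{sec:frame} lists the properties that this proof uses, and Section~\ref{sec:apps} verifies them for the other problems and for the deterministic algorithms.

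\subsection{Related Work}

Region growing is due to Leighton and Rao~\cite{LR99} and to Garg, Vazirani and Yannakakis~\cite{GVY96}. Seymour's refinement~\cite{Sey95} was extended in~\cite{ENSS98,ENRS00}, and Anand~\cite{Ana26} recently revisited its $\log\log n$ loss for offline problems such as cutwidth. R\"acke's construction~\cite{Rac08} also uses multiplicative weights to balance the per-edge charges of a metric decomposition, but does so before any request arrives.

The \textsc{LearnOrCover} method of~\cite{GKL21} has been extended to node-weighted Steiner problems, again in random order~\cite{KLLY26}. In adversarial order, Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26} obtain fractional algorithms by tracking a posterior estimate of the optimum. Bhore, Gupta and Kumar~\cite{BGK26} round increasing fractional solutions with an $O(\log\log n)$ loss for hitting set instances of low shallow-cell complexity. No such rounding exists for multicut, whose integrality gap is $\Omega(\log n)$.

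\section{Online Convex Optimization}\label{sec:oco}

We need only linear gain functions. Unlike those in~\cite{GMR25}, they take both signs.

\begin{definition}[OCO with Signed Linear Gains]
Fix costs $c\in\R_{>0}^m$. In each round $\tau$, the learner plays $x^\tau\in\R_{>0}^m$, is then fed a vector $g^\tau$ with $|g^\tau_e|\le c_e$ for all $e$, and gains $\ip{g^\tau,x^\tau}$. The vector $g^\tau$ may depend on the entire past, including $x^\tau$.
\end{definition}

The next bound is a cost-weighted form of the standard analysis of multiplicative weights~\cite{CMS07,AHK12}. It is proved in Appendix~\ref{sec:regret}. Absolute values are taken coordinatewise.

\begin{theorem}[Regret Bound]\label{thm:oco}
Given $M>0$, let $x^1_e=M/(mc_e)$ and $x^{\tau+1}_e=x^\tau_e\,\big(1+g^\tau_e/(2c_e)\big)$. Then for every $T$ and every $y\in\R^m_{\ge0}$ with $\ip{c,y}\le M$,
\[
 \sum_{\tau\le T}\ip{g^\tau,x^\tau}\;\ge\;\sum_{\tau\le T}\ip{g^\tau-\tfrac12|g^\tau|,\,y}\;-\;2M(1+\ln m).
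\]
\end{theorem}

Our cost analysis uses this inequality as a black box. The update rule matters only for termination and running time.

\section{Warm-Up: Undirected Edge Multicut}\label{sec:warm}

We merge parallel edges and delete edges of cost zero at the outset. Thus $m=|E|\le n^2$, and the costs $c_e$ are positive rationals. The relaxation is
\[
 \LP=\min\big\{\ip{c,x}\;:\;x\ge0,\ \ x(P)\ge1\text{ for every $j$ and every $s_j$--$t_j$ path $P$ in $G$}\big\}\le\OPT .
\]
Fix a feasible solution $x^\star$ that depends only on the input. For now, assume that we know a number $\Est\ge\ip{c,x^\star}$. Section~\ref{sec:guess} removes this assumption.

\subsection{The \LoC{} Algorithm}

Let $R$ be the set of edges deleted so far, and let $H_j=1+\frac12+\dots+\frac1j$, with $H_0=0$. The \emph{potential} of an edge is
\[
 \pi_e(R)=\begin{cases}H_{|C|-1}&\text{if $e\notin R$ and both ends of $e$ lie in the component $C$ of $G-R$,}\\ 0&\text{otherwise.}\end{cases}
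\]
It never increases as $R$ grows. We use harmonic numbers in place of logarithms so that all quantities are rational. Note that
\begin{equation}\label{eq:harm}
 H_{a-1}-H_{b-1}\ge\ln(a/b)\qquad\text{for integers }a\ge b\ge1 .
\end{equation}
Suppose that $i-1$ cuts have been bought so far. For a candidate cut $B$, define the \emph{drop} $\Delta_e(B)$ and the \emph{charge} $w_e(B)$ of each $e\in E$ by
\[
 \Delta_e(B)=\pi_e(R)-\pi_e(R\cup B),\qquad w_e(B)=\Delta_e(B)+\delta,\qquad\text{where }\delta=\frac1{i(i+1)}.
\]
Put $\Pi=1+H_{n-1}$ and $q=1/\Pi$, so that $0<q\,w_e(B)\le1$.

Now let $s$ and $t$ lie in the same component $C$ of $G-R$. Given lengths $x$, let $h(v)$ be the distance from $s$ to $v$ in $G-R$, and let $D=h(t)$. For $r\in[0,D)$, let $S_r=\{v\in C:h(v)\le r\}$. The \emph{level cut} $B_r$ consists of the edges of $G-R$ between $S_r$ and $C\setminus S_r$. There are fewer than $n$ distinct level cuts, and each separates $s$ from $t$.

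\begin{algorithm}[ht]
\caption{\LoC}\label{alg:cut}
\DontPrintSemicolon
Start the learner of Theorem~\ref{thm:oco} with $M=\Est$, and let $x$ denote its current play.\;
\ForEach{request $(s,t)$}{
 \While{$s$ and $t$ are connected in $G-R$}{
  Let $P$ be a shortest $s$--$t$ path in $G-R$ under $x$.\;
  \eIf{$x(P)<1/2$}{
   Feed $g=\kappa\mathbf 1_P$, where $\kappa=\min_{e\in P}c_e$. \tcp*{Learn}
  }{
   Let $B$ be the level cut minimizing $c(B)\big/\sum_e c_ew_e(B)x_e$. \tcp*{Offer}
   Feed $g=-\ell$, where $\ell_e=q\,c_e\,w_e(B)$. \tcp*{Charge}
   With probability $q$, set $R\gets R\cup B$. \tcp*{Sample}
  }
 }
}
\end{algorithm}

\subsection{Analysis of \LoC}

Each request causes at most one purchase, so $i\le k$ at every offer. Each purchase creates a new component, so also $i\le n$; this is why $k$ may be replaced by $\min(k,n)$. Define
\[
 \Lambda=2+2\ln\log_2\big(k(k+1)\big)=O(\log\log k).
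\]

\begin{theorem}\label{thm:main}
The expected cost of \LoC{} is at most
\[
 2\Lambda\big(\tfrac32\Pi+2+2\ln m\big)\cdot\Est=O(\log n\log\log k)\cdot\Est .
\]
\end{theorem}

Number the iterations of the while loop $\tau=1,2,\dots$ across all requests. Each is a \emph{learning step} or an \emph{offer}. Section~\ref{sec:guess} shows that there are finitely many with probability $1$. If iteration $\tau$ is an offer, write $B^\tau$, $w^\tau$ and $\ell^\tau$ for its cut, charges and loss. Otherwise, or if the run has ended, let $B^\tau=\emptyset$ and $w^\tau=\ell^\tau=0$.

\subsubsection{The Learner's Loss Pays for the Cuts}

\begin{lemma}[Cheap Level Cut]\label{lem:cut}
If $D>0$, some level cut $B$ satisfies $c(B)\le\frac{\Lambda}{D}\sum_e c_ew_e(B)x_e$.
\end{lemma}

\begin{proof}
For an edge $e=\{u,v\}$ of $G-R$ inside $C$ with $h(u)\le h(v)$, let $I_e=[h(u),h(v))$. Let $I_e=\emptyset$ for all other edges. We use three facts.
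\begin{enumerate}[nosep,label=(F\arabic*)]
\item The interval $I_e$ has length $|I_e|\le x_e$.
\item For $r\in[0,D)$, the cut $B_r$ equals $\{e:r\in I_e\}$ and is nonempty.
\item After $B_r$ is deleted, every component inside $C$ lies in $S_r$ or in $C\setminus S_r$.
\end{enumerate}
For $r\in[0,D]$, define
\[
 \vol(r)=\int_0^r c(B_z)\,dz=\sum_e c_e\,|I_e\cap[0,r)|,\qquad W=\vol(D),\qquad p(r)=\frac{\vol(r)}{W}.
\]
By (F2), $p$ is an increasing piecewise linear bijection from $[0,D]$ to $[0,1]$, with slope $c(B_r)/W$.

Fix $r\in[0,D)$ and let $\mu=|S_r|/|C|\in(0,1)$. If $I_e$ meets $[0,r)$, then $e$ has an end in $S_r$, so (F3) and~\eqref{eq:harm} give $\Delta_e(B_r)\ge\ln\frac1\mu$. If $I_e$ meets $[r,D)$, then $e$ has an end in $C\setminus S_r$, so $\Delta_e(B_r)\ge\ln\frac1{1-\mu}$. With (F1), this yields
\[
 x_e\,\Delta_e(B_r)\ge|I_e\cap[0,r)|\,\ln\frac1\mu+|I_e\cap[r,D)|\,\ln\frac1{1-\mu}.
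\]
Let $\ent(p)=p\ln\frac1p+(1-p)\ln\frac1{1-p}$. Multiplying by $c_e$ and summing,
\[
 \sum_e c_e\Delta_e(B_r)x_e\ge W\Big(p(r)\ln\frac1\mu+(1-p(r))\ln\frac1{1-\mu}\Big)\ge W\ent(p(r)),
\]
because the middle expression is smallest at $\mu=p(r)$. Also $\sum_ec_ex_e\ge W$ by (F1). Hence $\sum_ec_ew_e(B_r)x_e\ge W(\ent(p(r))+\delta)$, and
\begin{equation}\label{eq:int}
 \int_0^D\frac{c(B_r)}{\sum_ec_ew_e(B_r)x_e}\,dr\le\int_0^D\frac{p'(r)}{\ent(p(r))+\delta}\,dr=\int_0^1\frac{dp}{\ent(p)+\delta}.
\end{equation}
The function $\ent$ is symmetric about $1/2$, and $\frac1{k(k+1)}\le\delta\le\frac12$. So the last integral is at most
\[
 2\int_0^\delta\frac{dp}{\delta}+2\int_\delta^{1/2}\frac{dp}{p\ln(1/p)}=2+2\ln\log_2\frac1\delta\le\Lambda .
\]
The leftmost integrand in~\eqref{eq:int} is therefore at most $\Lambda/D$ for some $r$.
\end{proof}

Offers are made only when $D\ge1/2$. Hence every offer satisfies
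\begin{equation}\label{eq:pay}
 q\,c(B^\tau)\le2\Lambda\,\ip{\ell^\tau,x^\tau}.
\end{equation}

\subsubsection{The Optimum Has Small Loss}

\begin{lemma}[Static Loss]\label{lem:static}
$\EE\big[\sum_\tau\ip{\ell^\tau,x^\star}\big]\le\Pi\cdot\Est$.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,\dots$ be independent Bernoulli variables with mean $q$, where an offer in iteration $\tau$ is accepted if $Y_\tau=1$. The vector $w^\tau$ is determined by the input and $Y_1,\dots,Y_{\tau-1}$, so $\EE[q\,w_e^\tau]=\EE[Y_\tau w_e^\tau]$. In every run, the drops of the accepted offers telescope, and so
\begin{equation}\label{eq:budget}
 \sum_\tau Y_\tau w^\tau_e\le H_{n-1}+\sum_{i\ge1}\frac1{i(i+1)}=\Pi\qquad\text{for every }e .
\end{equation}
All terms are nonnegative, and $x^\star$ does not depend on the coins. Therefore
\[
 \EE\Big[\sum_\tau\ip{\ell^\tau,x^\star}\Big]=\sum_ec_ex^\star_e\;\EE\Big[\sum_\tau Y_\tau w^\tau_e\Big]\le\Pi\,\ip{c,x^\star}\le\Pi\cdot\Est.\qedhere
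\]
\end{proof}

\subsubsection{From Regret to the Competitive Ratio}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every vector fed to the learner has $|g_e|\le c_e$, so Theorem~\ref{thm:oco} applies with $y=x^\star$. In a learning step, $x^\tau(P)<1/2$ and $x^\star(P)\ge1$, and hence
\[
 \ip{g^\tau,x^\tau}<\kappa/2\le\ip{g^\tau-\tfrac12|g^\tau|,\,x^\star}.
\]
The regret inequality thus remains true when the learning steps are removed from both sides. In an offer, $g^\tau=-\ell^\tau$ and $g^\tau-\frac12|g^\tau|=-\frac32\ell^\tau$. So in every finite run,
\begin{equation}\label{eq:regret}
 \sum_\tau\ip{\ell^\tau,x^\tau}\le\frac32\sum_\tau\ip{\ell^\tau,x^\star}+2(1+\ln m)\,\Est .
\end{equation}
The expected cost of the algorithm is $\EE[\sum_\tau Y_\tau\,c(B^\tau)]=\EE[\sum_\tau q\,c(B^\tau)]$. Now apply~\eqref{eq:pay}, then~\eqref{eq:regret}, and then Lemma~\ref{lem:static}.
\end{proof}

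\subsection{Running Time and Guess-and-Double}\label{sec:guess}

In each learning step, mark one cheapest edge $e$ of $P$. It has $x_e<1/2$, and the step multiplies $x_e$ by $3/2$. Moreover $c_e\le c_e\,x^\star(P)\le\ip{c,x^\star}\le\Est$, so $x^1_e\ge1/m$. Learning steps decrease no coordinate, and an offer at worst halves each one. Hence, if $e$ is marked for the $j$-th time after $N$ offers, then
\[
 \frac1m\cdot2^{-N}\cdot(3/2)^{j-1}<\frac12 .
\]
So any initial part of the run with $N$ offers has $O(m(N+\log(2m)))$ learning steps. The number of offers for a request that arrives connected is geometric with mean $\Pi$. Each iteration multiplies the coordinates of $x$ by rationals of polynomial size. The algorithm therefore terminates with probability $1$ and runs in expected polynomial time.

To choose $\Est$, compute the value $\LP_j$ of the relaxation for the first $j$ requests. While $\LP_j=0$, the requested pairs are already disconnected in $G$. Otherwise assign request $j$ to phase $b$, where $b$ is the integer with $2^{b-1}<\LP_j\le2^b$. At the start of phase $b$, restart the learner with $\Est=2^b$, keeping $R$ and the counter $i$.

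The phases depend only on the input. The analysis above applies to the iterations of each phase, with $x^\star$ an optimal fractional solution for the requests up to the end of that phase. The values of $\Est$ sum to at most $4\,\LP$. The total expected cost is thus $O(\log n\log\log k)\cdot\LP$, which proves the randomized bound for problem (i).

\section{OCO for Problems with Budgeted Rounding}\label{sec:frame}

The cost analysis used the graph only to find short paths and to establish \eqref{eq:pay} and~\eqref{eq:budget}. We now state it in that generality.

\subsection{Problem Formulation}

There is a set $E$ of $m$ resources with positive costs. Requests arrive online, and the set $R$ of purchased resources must be enlarged to satisfy each one. Further purchases never violate a satisfied request.

Each request has a family of constraints $\ip{a,x}\ge1$ with $a\in\{0,1,2\}^E$. These hold for the indicator vector of every set that satisfies the request, and the family is nonempty unless $\emptyset$ satisfies the request. Let $\LP\le\OPT$ be the least cost of a vector $x\ge0$ that meets the constraints of all requests.

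\subsection{The General Algorithm}

A \emph{rounding oracle} is a deterministic procedure that receives the history, an unsatisfied request and a vector $x\in\R^E_{>0}$. It returns one of the following:
\begin{itemize}[nosep]
\item a constraint $a$ of the request with $\ip{a,x}<1/2$; or
\item an offer $(B,w)$, where $R\cup B$ satisfies the request and $w\in\R^E_{\ge0}$.
\end{itemize}

Fix $q\in(0,1]$, and use the phases of Section~\ref{sec:guess}. While the current request is unsatisfied, call the oracle on the learner's play. If it returns a constraint $a$, feed $g=\kappa a$, where $\kappa=\min_{e:a_e>0}c_e/a_e$. If it returns an offer, feed $g=-\ell$ with $\ell_e=q\,c_ew_e$, and buy $B$ with probability $q$.

\subsection{The Analysis}

\begin{lemma}\label{lem:frame}
Suppose that the offers of the oracle have the following properties.
\begin{enumerate}[nosep,label=(A\arabic*)]
\item \emph{(Cheap Offers)} $c(B)\le\alpha\sum_ec_ew_ex_e$.
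\item \emph{(Bounded Charges)} $w_e\le1/q$ for every $e$.
\item \emph{(Budget)} In every run and for every $e$, the charges $w_e$ of the accepted offers sum to at most $\Pi$.
\end{enumerate}
Then the algorithm has expected cost $O(\alpha(\Pi+\log(2m)))\cdot\LP$. A phase with $N$ offers makes $O(m(N+\log(2m)))$ oracle calls. If $q=1$, the algorithm is deterministic.
\end{lemma}

\begin{proof}
Fix a phase, with its $\Est$ and $x^\star$. In a learning step, the resource $e$ that attains $\kappa$ has $x_e<1/2$, and $x_e$ is multiplied by $3/2$. Since $c_e\le2\kappa\le2\kappa\ip{a,x^\star}\le2\,\Est$, we have $x^1_e\ge1/(2m)$. The bound on the number of calls follows as in Section~\ref{sec:guess}.

The choice of $\kappa$ and (A2) ensure that $|g_e|\le c_e$. A learning step has $\ip{g,x}<\kappa/2\le\frac12\ip{g,x^\star}$, so Theorem~\ref{thm:oco} again gives~\eqref{eq:regret}. The proof of Lemma~\ref{lem:static} applies with (A3) in place of~\eqref{eq:budget}. By (A1), the expected cost of the phase is
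\[
 \EE\Big[\sum_\tau q\,c(B^\tau)\Big]\le\alpha\,\EE\Big[\sum_\tau\ip{\ell^\tau,x^\tau}\Big]\le\alpha\big(\tfrac32\Pi+2+2\ln m\big)\,\Est .
\]
Summing over the phases completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

In each application below, the oracle runs in polynomial time and the charges are rationals of polynomial size. The relaxation can be solved in polynomial time, since shortest paths find its violated constraints. The running times therefore follow as in Section~\ref{sec:guess}.

\subsection{Symmetric Directed Multicut}\label{sec:sym}

We are given a digraph $G=(V,A)$ and a set $E\subseteq A$ of deletable arcs with costs. As before, we may assume that costs are positive and $m\le n^2$. A request $(s,t)$ is satisfied when $s$ and $t$ lie in different strongly connected components of $G-R$. We assume that $R=E$ would satisfy every request.

Arcs outside $E$ always have length $0$. The constraints of a request are $x(P)+x(P')\ge1$, for every path $P$ from $s$ to $t$ and every path $P'$ from $t$ to $s$ in $G$.

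\begin{theorem}\label{thm:sym}
Online symmetric directed multicut has a randomized $O(\log n\log\log k)$-competitive algorithm.
\end{theorem}

\begin{proof}
Define $\pi_e$, $\Delta_e$, $w_e$, $\Pi$ and $q$ as in Section~\ref{sec:warm}, reading ``component'' as ``strongly connected component''. Let $C$ be the component of $G-R$ that contains $s$ and $t$. The oracle computes shortest paths in $G-R$ from $s$ to $t$ and from $t$ to $s$. If their total length is below $1/2$, it returns the corresponding constraint.

Otherwise, after possibly exchanging $s$ and $t$, the distance $D$ from $s$ to $t$ is at least $1/4$. Let $h(v)$ be the distance from $s$ to $v$ in $G-R$. For $r\in[0,D)$, let $S_r=\{v\in C:h(v)\le r\}$, and let $B_r$ be the set of arcs of $G-R$ from $S_r$ to $C\setminus S_r$. These arcs have positive length, so they are deletable, and deleting them satisfies the request. The oracle offers the cut $B=B_r$ that minimizes $c(B)/\sum_ec_ew_e(B)x_e$, with charges $w(B)$.

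(\emph{Cheap Offers}): For an arc $e=(u,v)$ of $G-R$ inside $C$, let $I_e=[h(u),h(v))$, which is empty if $h(v)\le h(u)$. Fact (F1) is the triangle inequality. Fact (F2) holds by definition and because $C$ is strongly connected. Fact (F3) holds because no arc from $S_r$ to $C\setminus S_r$ survives. The proof of Lemma~\ref{lem:cut} now applies unchanged, and gives (A1) with $\alpha=4\Lambda$.

(\emph{Bounded Charges and Budget}): Each potential lies in $[0,H_{n-1}]$ and never increases. This gives (A2), and gives (A3) as in~\eqref{eq:budget}. Lemma~\ref{lem:frame} completes the proof.
\end{proof}

\subsection{Vertex Multicut and Subset Feedback Vertex Set}\label{sec:vertex}

In both problems the graph is known, and the algorithm deletes a growing set $X$ of vertices and pays their costs. Some vertices may be undeletable, provided that the instance is feasible. In \emph{vertex multicut}, the graph is undirected and a request $(s,t)$ demands that $G-X$ contain no $s$--$t$ path. In \emph{subset feedback vertex set}, the graph is directed and a request $v$ demands that $G-X$ contain no directed cycle through $v$.

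\begin{theorem}
Both problems have randomized $O(\log n\log\log k)$-competitive algorithms.
\end{theorem}

\begin{proof}
View an undirected edge as two opposite arcs. Split each vertex $v$ into an arc $(v^-,v^+)$, which is deletable at cost $c_v$ if $v$ is deletable. Replace each original arc $(u,v)$ by an undeletable arc $(u^+,v^-)$.

Suppose that the arcs of the vertices in $X$ have been deleted. Then $s^-$ and $t^-$ are strongly connected exactly when the undirected graph $G-X$ has an $s$--$t$ path. Likewise, $v^-$ and $v^+$ are strongly connected exactly when the digraph $G-X$ has a cycle through $v$. Both problems are thus special cases of Theorem~\ref{thm:sym}, on $2n$ vertices.
\end{proof}

\subsection{Deterministic Algorithms}

Randomness served only to keep the gradients small. We can truncate the charges instead, at the price of a weaker version of Lemma~\ref{lem:cut}.

\begin{theorem}
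Problems (i)--(iv) have deterministic $O(\log n\log k)$-competitive algorithms.
\end{theorem}

\begin{proof}
Use the oracle of Section~\ref{sec:warm} for (i) and that of Section~\ref{sec:sym} for (iii), but with $q=1$ and the charges
\[
 w_e(B)=\tfrac12\big(\min(1,\Delta_e(B))+\delta\big).
\]
These are at most $1$ and are smaller than the earlier charges. So (A2) holds, and (A3) holds with $\Pi=1+H_{n-1}$.

For (A1), return to the proof of Lemma~\ref{lem:cut}. If $\mu\le1/2$, then $\Delta_e(B_r)\ge\ln2$ whenever $I_e$ meets $[0,r)$. If $\mu>1/2$, the same holds whenever $I_e$ meets $[r,D)$. In either case, with $p=p(r)$,
\[
 \sum_ec_ew_e(B_r)x_e\ge\frac W2\big(\ln2\cdot\min(p,1-p)+\delta\big).
\]
The right-hand side of~\eqref{eq:int} becomes
\[
 \int_0^1\frac{2\,dp}{\ln2\cdot\min(p,1-p)+\delta}=\frac4{\ln2}\,\ln\Big(1+\frac{\ln2}{2\delta}\Big)=O(\log k).
\]
Since $D\ge1/4$, property (A1) holds with $\alpha=O(\log k)$. Apply Lemma~\ref{lem:frame}, and use the reductions of Section~\ref{sec:vertex} for (ii) and (iv).
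\end{proof}

\section{Closing Remarks}

For multicut, the cost of learning the fractional optimum and the cost of rounding it need not multiply, even in adversarial order. The reason is that region growing charges each edge against a logarithmic budget, and this budget survives arbitrary changes of the lengths between cuts.

\paragraph{Future Directions.} A factor of $\log\log k$ remains between the upper and lower bounds in general graphs. It enters only through Lemma~\ref{lem:cut}: an oracle with $\alpha=O(1)$ and $\Pi=O(\log n)$ would close the gap. We also do not know whether a deterministic algorithm can achieve ratio $o(\log^2n)$ in general graphs.

\appendix

\section{Proof of the Regret Bound}\label{sec:regret}

\begin{proof}[Proof of Theorem~\ref{thm:oco}]
Fix $e$ and let $z_\tau=g^\tau_e/(2c_e)\in[-\frac12,\frac12]$. The update rule keeps $x_e$ positive, and gives
\[
 \sum_{\tau\le T}g^\tau_ex^\tau_e=2c_e\,(x^{T+1}_e-x^1_e)=2c_e\,x^{T+1}_e-2M/m .
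\]
Suppose that $y_e>0$. We have $y_e/x^1_e=mc_ey_e/M\le m$, and $\ln(1+z)\ge z-z^2\ge z-|z|/2$ for $|z|\le1/2$. Since every positive number exceeds its logarithm,
\[
 x^{T+1}_e\ge y_e\ln\frac{x^{T+1}_e}{y_e}=y_e\Big(\sum_{\tau\le T}\ln(1+z_\tau)-\ln\frac{y_e}{x^1_e}\Big)\ge y_e\Big(\sum_{\tau\le T}\big(z_\tau-\tfrac12|z_\tau|\big)-\ln m\Big).
\]
The resulting bound on $x^{T+1}_e$ is trivial when $y_e=0$. Combining the two displays,
\[
 \sum_{\tau\le T}g^\tau_ex^\tau_e\ge y_e\sum_{\tau\le T}\big(g^\tau_e-\tfrac12|g^\tau_e|\big)-2c_ey_e\ln m-2M/m .
\]
Sum over $e$ and use $\ip{c,y}\le M$.
\end{proof}

\section{Tight Bounds on Trees}\label{sec:trees}

On trees the budgets can be laid out in advance, and no learner is needed. The upper bound below combines heavy paths, as used for online tree augmentation in~\cite{NUW19}, with the ranking rule of Even and Smorodinsky~\cite{ES14}. The lower bound is the standard one for hitting intervals (see~\cite{AAABN06,ES14}), and is included for completeness.

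\begin{theorem}
Let $\lambda=1+\log_2n$. Online edge multicut on trees has a deterministic $24\lambda$-competitive algorithm. Every randomized algorithm has ratio $\Omega(\log n)$, even on a path with unit costs.
\end{theorem}

\begin{proof}
(\emph{Chains}): Round the costs up to powers of two, which at most doubles $\OPT$. Root the tree and take its heavy-path decomposition. The parent edges of the vertices of one heavy path form a \emph{chain}, and the chains partition the edges. A requested path consists of at most $2\log_2n$ \emph{prefixes} (top segments) of chains, one for each light edge it uses, and at most one further \emph{interval}, in the chain of the lowest common ancestor.

(\emph{Representatives}): A prefix is represented by the topmost of its cheapest edges. Within each chain, number the edges of each cost $1,2,\dots$ from the top. The \emph{rank} of an edge is the exponent of the largest power of two dividing its number. There are at most $\lambda$ ranks, and between two edges of equal cost and rank lies an edge of that cost and higher rank. An interval is represented by the edge of highest rank among its cheapest edges.

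(\emph{Algorithm}): Each edge $f$ has a prefix account of capacity $\lambda c_f$ and an interval account of capacity $c_f$. When request $j$ arrives connected, pay the same amount $y_j$ into the appropriate account of each of its representatives, stopping when some account is full. Delete every edge that has a full account. This cuts the requested path.

(\emph{Cost}): A deleted edge costs either its interval balance or $1/\lambda$ times its prefix balance. Each request pays into at most one interval account and at most $2\lambda$ prefix accounts. So the total cost is at most $3\sum_jy_j$.

Now fix an edge $e$ of the optimum. Any prefix or interval containing $e$ has a representative of some cost $\gamma\le c_e$. For each $\gamma$, only the topmost edge of cost $\gamma$ in the chain can represent such a prefix. For each $\gamma$ and each rank, only one edge can represent such an interval. Indeed, suppose that two did. Their intervals both contain $e$, so they cover everything between the two edges. One of the intervals would then contain an edge of cost $\gamma$ and higher rank, a contradiction.

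Hence the amounts $y_j$ of the requests whose paths contain $e$ sum to at most $\sum_{\gamma\le c_e}2\lambda\gamma\le4\lambda c_e$. Every requested path contains an edge of the optimum. The total cost is therefore at most $3\cdot4\lambda\cdot2\,\OPT$.

(\emph{Lower Bound}): Let $J_0$ be a path of $2^d$ unit-cost edges, and let $J_{j+1}$ be a uniformly random half of $J_j$. Request the endpoints of $J_0,\dots,J_d$ in turn, so that $\OPT=1$. After $J_j$ is served it contains a deleted edge. For $j<d$, that edge lies in $J_j\setminus J_{j+1}$ with probability $1/2$. These $d$ sets and $J_d$ are disjoint, so the expected cost is at least $1+d/2$.
\end{proof}

\end{document}
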